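\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\negl}{O(T^{-\infty})}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step (#1).}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Cube-root bound for HAM with L\'evy noise]{A cube-root fluctuation bound for the hyperbolic Anderson model with L\'evy white noise}
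\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time behavior of the hyperbolic Anderson model (HAM) on the line, driven by a centered compound Poisson white noise whose jumps have a bounded density and finite variance. For every such noise, we prove that $\log|u(t,x)|=\mu t+O(t^{1/3+\eps})$ almost surely, with $\mu>0$. We also show that the spatial increments of $\log|u|$ are at most Brownian, up to a factor $t^\eps$, and that $u(t,x)$ is essentially determined by the noise within distance $t^{2/3+\eps}$ of $x$. These upper bounds have the Kardar--Parisi--Zhang exponents, although the solution changes sign and obeys no comparison principle. We do not obtain matching lower bounds. The proof removes a strip of noise along an adapted interface between two point sources, and shows that the dominant paths rarely meet this strip.
\end{abstract}

\maketitle

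\section{Introduction}

The subject of this paper is the growth, as $t\to\infty$, of the solution to the hyperbolic Anderson model
\begin{align}\label{SWE}
\begin{cases}
(\partial_t^2-\partial_x^2)u=u\dot L,\\
u(0,\cdot)=1,\quad \partial_tu(0,\cdot)=0,
\end{cases}
\qquad (t,x)\in\R_+\times\R .
\end{align}
Here $\dot L$ is a pure-jump L\'evy white noise. The assumptions and the main result are in Section \ref{SS13}.

\subsection{Limit theorems for the hyperbolic Anderson model}

At a fixed time, the fluctuations of $u$ are well understood. Following the work of Huang, Nualart, and Viitasaari \cite{HNV} on the heat equation, Balan and Zheng \cite{BZ} proved a central limit theorem for the spatial integrals of $u$. Balan, Xia, and Zheng \cite{BXZ} showed that this Gaussian behavior is visible along almost every realization of the noise; see \cite{BKS} for colored noises.

As \cite{BXZ} recalls, this line of research was partly motivated by intermittency, which is a long-time phenomenon. For wave equations, intermittency has been studied through the growth of moments \cite{DM,CJKS,BN,BCW}. Moments are governed by rare events, so they leave open two basic questions about a typical realization. How fast does $|u(t,x)|$ grow, and how large are the fluctuations of $\log|u(t,x)|$?

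\subsection{The KPZ exponents}

For the heat equation with multiplicative noise, $\log u$ solves the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}. Models in its universality class should have fluctuations of order $t^{1/3}$, a correlation length of order $t^{2/3}$, and increments of order $r^{1/2}$ over shorter distances $r$. The exponent $1/3$ is known for models with exact formulas or explicit invariant measures; see, for example, \cite{BDJ,BQS,KSZ}.

Progress without such a structure is recent. For rotationally invariant first-passage percolation, fluctuation bounds of order $t^{1/2-c}$ are given in \cite{BSS,AB}. According to \cite[Section 1.1]{KSZ}, preliminary preprints by Armstrong and by Bou-Rabee, Yang, and Zhang report convergence to the directed landscape for certain planar first- and last-passage models. We know these preprints only through that account, and we claim no priority for our method in the setting of passage times.

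Passage times and positive partition functions are monotone: allowing more paths can only improve them. The solution to \eqref{SWE} is instead a sum over paths with \emph{random signs}, and any group of paths may cancel any other. On the basis of simulations and a replica argument, Medina, Kardar, Shapir, and Wang \cite{MKSW} predicted in 1989 that such sums scale like their positive counterparts; see also \cite{KH}. For the wave equation with Gaussian noise, the comparison of $\log|u|$ with KPZ is discussed in \cite{Chen}. Our aim is to prove the three predicted upper bounds for \eqref{SWE}, at a fixed and arbitrary noise strength.

\subsection{The L\'evy noise and the main result}\label{SS13}

Let $N$ be a Poisson random measure on $\R_+\times\R\times\R$ with intensity $dt\,dx\,\nu(dz)$, let $\widehat N$ be its compensated version, and put $L(A)=\int_{A\times\R}z\,\widehat N(dt,dx,dz)$. We assume throughout that:
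\begin{enumerate}[(a)]
\item $\nu$ is a finite nonzero measure with a bounded density;
\item $\int z^2\,\nu(dz)<\infty$ and $\int z\,\nu(dz)=0$.
\end{enumerate}
Equation \eqref{SWE} is understood in the It\^o sense:
\[
u(t,x)=1+\frac12\int_0^t\int_\R\ind_{\{|x-y|<t-s\}}u(s,y)\,L(ds,dy).
\]
It has a unique predictable solution with locally bounded second moments \cite[Theorem 1.1]{BN}. Under our assumptions, $L=\sum_a z_a\delta_a$ is a sum of point masses. Write $p\prec q$ if $q$ lies in the open forward light cone of $p$. Iterating the equation gives
\begin{align}\label{chain}
u(q)=\sum_{n\ge0}\ \sum_{a_1\prec\dots\prec a_n\prec q}w_{a_1}\cdots w_{a_n},
\qquad w_a\coloneqq z_a/2 .
\end{align}
We work with this version of the solution. It is piecewise constant and almost surely never zero.

\begin{theorem}\label{main}
There is a constant $\mu\in(0,\infty)$, depending only on $\nu$, such that the following hold for all $\eps>0$ and $\kappa\ge1$. The constant $C$ depends only on $\nu$, $\eps$, and $\kappa$, and $t\geq 1$.
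\begin{enumerate}[\rm(i)]
\item We have $\big\|\log|u(t,x)|-\mu t\big\|_{L^\kappa}\le Ct^{1/3+\eps}$. Moreover, almost surely,
\[
\sup_{|x|\le t}\big|\log|u(t,x)|-\mu t\big|=O(t^{1/3+\eps})\qquad\text{as }t\to\infty .
\]
\item For all $x,y\in\R$,
\[
\big\|\log|u(t,x)|-\log|u(t,y)|\big\|_{L^\kappa}\le Ct^{\eps}(1+|x-y|)^{1/2}.
\]
\item There is a random variable $\hat u(t,x)$, depending only on the noise in the rectangle $[0,t]\times[x-t^{2/3+\eps},x+t^{2/3+\eps}]$, such that
\[
\PP\big(|\hat u(t,x)/u(t,x)-1|>e^{-t^{1/3}}\big)\le Ct^{-\kappa}.
\]
\item As $t\to\infty$, we have $\sup_{v\in\R}\PP\big(\big|\log|u(t,x)|-v\big|\le t^{1/6-\eps}\big)\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) We expect the exponents in parts (i)--(iii) to be optimal, but we do not prove this. Part (iv) only shows that the fluctuations are at least polynomial. Gaussian noise and infinite L\'evy measures are not covered.

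(ii) The main work is part (ii), and here is the idea. Put two sources at distance $r$, and give the second one an advantage $s$ on the logarithmic scale. Their regions of dominance are separated by an adapted curve, like the competition interface of \cite{FP}. Remove a strip of unit width along this curve and close the gap. This preserves the law of the noise and changes $r$ into $r-1$. The amplitude at a later time is affected only if the two sources contribute almost equally to it. Integrating over $s$, we find that the mean square increment grows by at most $t^\eps$ from $r-1$ to $r$.

Because of cancellations, a last-passage description of $\log|u|$ holds only up to an error at each concatenation. These errors would add up to order $t$ along a path. We avoid this by building the interface on a bounded number of scales (Section \ref{SS32}) and by comparing the two noises through an exact linear identity (Section \ref{SS33}).
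\end{remark}

Section \ref{S2} contains the notation and the a priori estimates. Theorem \ref{main} is proved in Section \ref{S3}, with the help of two lemmas whose proofs are in Appendix \ref{APP}.

\section{Preliminaries}\label{S2}

\subsection{Notations}

The sum \eqref{chain} depends only on the weights and on the order $\prec$. After a dilation, we may thus assume that the atoms form a Poisson process $\Pi$ of unit intensity, which we extend to $\R^2$. The weights $w_a$ are i.i.d., with a bounded density and finite variance. By \emph{noise} we mean $\Pi$ together with its weights.

For points $p=(t_p,x_p)$ and $q=(t_q,x_q)$, write $p\preceq q$ if $|x_q-x_p|\le t_q-t_p$. The proper time and the slope of the segment $[p,q]$ are
\[
|pq|=\sqrt{(t_q-t_p)^2-(x_q-x_p)^2},\qquad \sv(p,q)=\frac{x_q-x_p}{t_q-t_p}.
\]
Given a large time $T$, we add an element $*$ that lies above all points with $t_p\le T$. We set $t_*=T$ and let $[p,*]$ be the segment from $p$ to $(T,x_p)$. Thus $|p\,{*}|=T-t_p$ and $\sv(p,*)=0$.

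Let $p\preceq q$, where $q=*$ is allowed. A \emph{chain} from $p$ to $q$ is a possibly empty sequence $a_1,\dots,a_n\in\Pi$ with $p\prec a_1\prec\dots\prec a_n\prec q$. Its weight is $w_{a_1}\cdots w_{a_n}$, and its \emph{path} consists of the segments joining $p,a_1,\dots,a_n,q$. Let $U(p,q)$ be the sum of the weights of these chains, and let $U(p,q)=0$ if $p\not\preceq q$. Put
\[
h(p,q)=\log|U(p,q)|,\qquad g(p)=h(p,*),\qquad d_{p,q}(m)=h(p,q)-h(p,m)-h(m,q),
\]
with $g(*)=0$. By time reversal,
\begin{align}\label{rev}
\{u(t,x)\}_{0\le t\le T,\,x\in\R}\overset{\rm law}{=}\{U((T-t,x),*)\}_{0\le t\le T,\,x\in\R}.
\end{align}
Lorentz transformations preserve area and order. Hence, for $q\neq *$, the law of $U(p,q)$ depends only on $|pq|$.

We also need a local version of $U$. Let $J\ge2$ be an integer and $\ell=t_q-t_p$. Define $U_J(p,q)$ by keeping only the chains whose path is within spatial distance $\ell/J$ of $[p,q]$ at the times $t_p+j\ell/J$, $0<j<J$. It depends only on the noise within spatial distance $3\ell/J$ of $[p,q]$. It is unchanged when the noise and the endpoints are dilated together. Put $h_J=\log|U_J|$.

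We write $\negl$ for a quantity that is $O(T^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\negl$. The letter $K$ denotes a deterministic quantity with $\log^2T\le K=T^{o(1)}$, which may change from one occurrence to the next. All points lie within distance $O(T)$ of the origin. Finally, $\|\cdot\|_\kappa$ is the norm of $L^\kappa(\PP)$.

\subsection{Preliminary results}

As the weights have a bounded density, there is $C_0\ge1$ such that $\E|b+cw|^{-1/2}\le C_0|c|^{-1/2}$ for all complex $b,c$. If a polynomial $P$ is affine in each weight, then by iteration
\begin{align}\label{anti}
\E\,\big|(\partial_{w_1}\cdots\partial_{w_n}P)/P\big|^{1/2}\le C_0^n
\end{align}
for distinct weights $w_1,\dots,w_n$. In particular, if the longest chain from $p$ to $q$ has $n_0$ points, then
\begin{align}\label{crude}
\E\big[|U(p,q)|^{-1/2}\,\big|\,\Pi\big]\le C_0^{n_0}.
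\end{align}
Together with $|U(p,q)|\le\prod_{p\prec a\prec q}(1+|w_a|)$, this gives $\|h(p,q)\|_\kappa\le C(1+t_q-t_p)^2$. Events of probability $\negl$ can therefore be ignored when we take expectations.

\begin{lemma}\label{lem:neg}
There are $c,C>0$ such that $\E|U(p,q)|^{-1/2}\le Ce^{-c|pq|}$ for all $p\preceq q$ in $\R^2$.
\end{lemma}

\begin{proof}
Take area-preserving light-cone coordinates $(\alpha,\beta)$, directed backward from $q$, in which the region between $p$ and $q$ is $(0,n)^2$ with $n=|pq|/\sqrt2$. Let $\psi(n)$ be the expectation to be bounded. The expected number of chains with $k$ points is $n^{2k}/k!^2$. Hence $\E C_0^{2n_0}\le e^{2C_0n}$, and $\psi$ is locally bounded by \eqref{crude}.

If independent random variables have densities bounded by $B$, then any linear combination with a unit vector of coefficients has a density bounded by $\sqrt2B$; see \cite[Theorem 1.2]{RV}. Therefore
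\begin{align}\label{RV}
\E\Big|b+\sum_jc_jw_j\Big|^{-1/2}\le C_1\Big(\sum_jc_j^2\Big)^{-1/4},\qquad b,c_j\in\R.
\end{align}
Fix an integer $J$ with $C_1J^{-1/4}\le1/8$. For $1\le j\le J$, let $a_j=(\alpha_j,\beta_j)$ be the point of $\Pi\cap(0,\infty)^2$ that minimizes $\theta^j\alpha+\theta^{-j}\beta$. Let $k_j$ be the number of indices $i$ with $a_i=a_j$. The law of $\theta^j\alpha_j$ depends neither on $\theta$ nor on $j$, so we can fix $\theta$ so large that $\E k_j\le2$ for all $j$. Then fix $c>0$ with $\E[k_je^{c(\alpha_j+\beta_j)}]\le4$ for all $j$.

Outside an event of probability $Je^{-c'n^2}$, all the $a_j$ lie in $(0,n)^2$. By \eqref{crude} and the Cauchy--Schwarz inequality, this event contributes at most $Ce^{-cn}$ to $\psi(n)$. Off this event, the $a_j$ are maximal among the points between $p$ and $q$. So $U(p,q)$ is a jointly affine function of their weights, with coefficients $U(p,a_j)$. Applying \eqref{RV} and then Jensen's inequality to $\sum_jU(p,a_j)^2/k_j$, we get
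\[
\psi(n)\le Ce^{-cn}+\frac1{8J}\sum_{j=1}^J\E\big[k_j^{1/4}|U(p,a_j)|^{-1/2};\,a_j\in(0,n)^2\big].
\]
Given $a_j$, the noise in its backward cone has its original law and is independent of $k_j$. Moreover, $|pa_j|/\sqrt2\in[n-\alpha_j-\beta_j,n]$. Thus $S=\sup_{n'\le n}e^{cn'}\psi(n')$ satisfies $S\le C+S/2$, and the lemma follows.
\end{proof}

The next lemma says that $h$ behaves like a last-passage time, up to an error $K$ per concatenation.

\begin{lemma}\label{lem:lpp}
W.o.p., the following hold for all $p\preceq q$, including $q=*$.
\begin{enumerate}[\rm(a)]
\item $-K\le h(p,q)\le K(1+t_q-t_p)^2$.
\item $d_{p,q}(m)\ge-K$ for all $m$. Hence $h(p',q')\le h(p,q)+K$ if $p\preceq p'\preceq q'\preceq q$.
\item At each time in $[t_p,t_q]$ there is a point $m$ with $d_{p,q}(m)\le K$.
\item For all $J$, we have $|U_J(p,q)/U(p,q)-1|\le\exp(JK-\inf d_{p,q}(m))$, where $m$ ranges over the points at spatial distance more than $(t_q-t_p)/J$ from $[p,q]$.
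\item If $t_a=t_b\le t_m=t_{m'}$, $x_a\le x_b$, and $x_m\le x_{m'}$, then
\[
h(a,m')+h(b,m)\le h(a,m)+h(b,m')+K.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
W.o.p., each unit square contains at most $K$ points, and $|\log|w_a||\le K$ for all $a$. This gives the upper bound in (a). Given $\Pi$, the set $\{a\in\Pi:p\prec a\prec q\}$ takes only polynomially many values as $p,q$ vary. Since $\partial_{w_a}U(p,q)=U(p,a)U(a,q)$, a union bound and \eqref{anti} give, w.o.p.,
\begin{align}\label{sup0}
h(p,q)\ge h(p,a)+h(a,q)-K\qquad\text{whenever $a\in\Pi$ and $p\prec a\prec q$}.
\end{align}
By Lemma \ref{lem:neg} and Mecke's formula, w.o.p.\ $h(a,b)\ge-K$ for all $a\preceq b$ in $\Pi$. If there is no point between $p$ and $q$, then $h(p,q)=0$. Otherwise, apply \eqref{sup0} at a minimal such point $a$ and at a maximal such point $b\succeq a$. This proves (a).

Let $p\preceq m\preceq q$. We have $U(p,m)=1+\sum_{p\prec a\prec m}U(p,a)w_a$. So $h(p,m)\le h(p,a)+K$, where either $a=p$, or $a\in\Pi$ and $p\prec a\prec m$. Likewise $h(m,q)\le h(b,q)+K$, where either $b=q$, or $b\in\Pi$ and $m\prec b\prec q$. Now (b) follows from \eqref{sup0} and $h(a,b)\ge-K$.

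Fix times $t_p<t_1<\dots<t_n\le t_q$. Group the chains according to the segments $[a_j,b_j]$ of their paths with $t_{a_j}<t_j\le t_{b_j}$. There are at most $e^{nK}$ groups, and each group determines the positions $m_j$ at the times $t_j$. Put $m_0=b_0=p$ and $m_{n+1}=a_{n+1}=q$. The sum over a group is a product of at most $2n$ weights and of the factors $U(b_j,a_{j+1})$, where a factor is omitted if two consecutive segments coincide. By (a) and (b), the logarithm of its modulus is at most
\[
nK+\sum_{j=0}^nh(m_j,m_{j+1})\le nK+h(p,q)-\max_jd_{p,q}(m_j).
\]
Summing over all groups with $n=1$ gives (c). Summing over the groups excluded from $U_J$ gives (d).

For (e), assume that the left side is finite. Bisect repeatedly with (c) to obtain a polygonal line from $a$ to $m'$ whose edges have duration at most one. This takes $O(\log T)$ generations. By (b), each edge $[e,e']$ satisfies $h(a,m')\le h(a,e)+h(e,e')+h(e',m')+K$. By (a) and (b), we get $d_{a,m'}\le K$ on the whole line. This line meets the analogous one from $b$ to $m$, and we apply (b) twice at a common point.
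\end{proof}

The next two lemmas adapt classical arguments from first-passage percolation: the martingale bound of Kesten \cite{Kes}, and the curvature arguments of Newman and Piza \cite{NP} and Newman \cite{New}.

\begin{lemma}\label{lem:shape}
There is $\mu\in(0,\infty)$ such that w.o.p., for all $p\preceq q$, including $q=*$,
\[
\big|h(p,q)-\mu|pq|\big|\le K(1+t_q-t_p)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $p\preceq q$ in $\R^2$, put $\ell=t_q-t_p$, and divide $[t_p,t_q]\times\R$ into $\lceil\ell\rceil$ equal time slabs. For each slab, $h(p,q)$ is w.o.p.\ within $K$ of the maximum of $h(p,m)+h(m',q)$ over $m\preceq m'$ on its two faces. This maximum does not depend on the noise in the slab. Burkholder's inequality thus gives $\|h(p,q)-\E h(p,q)\|_\kappa\le C_\kappa K(1+\ell)^{1/2}$ for every $\kappa$.

Write $\E h(p,q)=\sm(|pq|)$. By Lemma \ref{lem:lpp}(a,b), for $a,b=O(T)$,
\begin{align}\label{msup}
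\sm(a)\ge-K,\qquad \sm(a+b)\ge\sm(a)+\sm(b)-K.
\end{align}
If a sequence satisfies $b_{i+j}\ge b_i+b_j-C\sqrt{i+j}$, then $b_n/n$ converges in $(-\infty,\infty]$; see \cite{Ham}. With \eqref{msup}, this shows that $\sm(a)/a$ has a limit $\mu$. It is positive by Lemma \ref{lem:neg} and Jensen's inequality.

Next, apply Lemma \ref{lem:lpp}(c) at time $a$ to the points $(0,0)$ and $(2a,0)$. Move the resulting point to $\{a+1\}\times\Z$ in the first half and to $\{a-1\}\times\Z$ in the second half. The concentration bound and \eqref{msup} give $\sm(2a)\le2\sm(a+1)+a^{1/2+o(1)}$. Iterate this inequality for the function $\sm(\cdot+2)$, and iterate \eqref{msup} with $a=b$. We obtain $\mu<\infty$ and $|\sm(a)-\mu a|\le a^{1/2+o(1)}$.

This proves the lemma for all pairs of lattice points. Moving $p$ and $q$ by $O(1)$ changes $|pq|$ by $O((1+\ell)^{1/2})$, so Lemma \ref{lem:lpp}(a,b) extends it to all pairs in $\R^2$. Finally, $g(p)=\max_{t_m=T}h(p,m)+O(K)$.
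\end{proof}

The function $\sqrt{1-v^2}$ has second derivative at most $-1$. So Lemma \ref{lem:shape} implies that w.o.p.
\begin{align}\label{curv}
d_{p,q}(m)\ge\frac\mu2(t_m-t_p)\big(\sv(p,m)-\sv(p,q)\big)^2-K(1+t_q-t_p)^{1/2}.
\end{align}
By Lemma \ref{lem:lpp}(d), it follows that for each fixed $c>0$, w.o.p.
\begin{align}\label{loc}
|h_J(p,q)-h(p,q)|\le1\qquad\text{if }p\preceq q,\ \ \ell=t_q-t_p\ge T^c,\ \text{ and }J\le2\ell^{1/5}.
\end{align}

\begin{lemma}\label{lem:g}
W.o.p., the following hold for all points with time at most $T$.
\begin{enumerate}[\rm(a)]
\item If $\ell=t_m-t_p\ge1$, $\lambda\geq0$, and $d_{p,*}(m)\le\lambda$, then $|x_m-x_p|\le K\ell^{3/4}+C\sqrt{\lambda\ell}$.
\item $|g(p)-g(p')|\le K(1+|p-p'|)$.
\item $|g(t,x)-g(t+\ell,x)-\mu\ell|\le K(1+\ell)^{3/4}$ for $\ell\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $m_0=m$. As long as $t_p+2^{j+1}\ell\le T$, choose $m_{j+1}$ at this time with $d_{m_j,*}(m_{j+1})\le K$. There are $O(\log T)$ steps. By induction, $d_{p,*}(m_j)$ and $d_{p,m_{j+1}}(m_j)$ are at most $\lambda+K$. By \eqref{curv}, the slopes $\sv(p,m_j)$ and $\sv(p,m_{j+1})$ differ by at most $K(2^j\ell)^{-1/4}+C(\lambda/2^j\ell)^{1/2}$. The last slope obeys the same bound, by \eqref{curv} with $q=*$. Now sum over $j$.

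(b) Suppose that $|p-p'|\le1$. By (a), there is $\ell=T^{o(1)}$ such that the point $m$ at time $t_p+\ell$ given by Lemma \ref{lem:lpp}(c) satisfies $|x_m-x_p|\le\ell/2$. Then $p'\preceq m$, so $g(p)\le g(m)+K\le g(p')+K$. If $t_p+\ell>T$, both values are $O(K)$.

(c) The lower bound follows from Lemmas \ref{lem:lpp}(b) and \ref{lem:shape}. For the upper bound, take $m$ at time $t+\ell$ from Lemma \ref{lem:lpp}(c), and use Lemma \ref{lem:shape} together with (a) and (b).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

\subsection{Two competing sources}\label{SS31}

In Sections \ref{SS31}--\ref{SS33}, $T$ is an integer, $\eta>0$ is small and fixed, and $M=\lceil T^\eta\rceil$. Thus $K$ is eventually smaller than every power of $M$. All estimates are uniform in $r\in[10M,2T]$ and $|s|\le T^2$, and pathwise statements are understood to hold w.o.p.

Put $o_-=(0,0)$, $o_+=(0,r)$, and $D_r=g(o_+)-g(o_-)$. Define
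\[
f(m)=\max\{h(o_-,m),\,s+h(o_+,m)\},\qquad H=f(*),\qquad d(m)=H-f(m)-g(m).
\]
Then $d\ge-K$, and the nearly optimal positions at time $t$ form the sets
\[
\G_\lambda(t)=\{x:d(t,x)\le\lambda\}.
\]
When the time is clear, we identify a position $x$ with the point $(t,x)$.

A point $m$ with $f(m)>-\infty$ has an \emph{ancestor} at each earlier time, that is, a point $a$ with $f(m)\le f(a)+h(a,m)+K$. By Lemma \ref{lem:lpp}(b), an ancestor satisfies
\begin{align}\label{anc}
d(a)\le d(m)+K,\qquad d_{a,*}(m)\le d(m)+K .
\end{align}
Points close to a nearly optimal point are nearly optimal: for $W\ge1$,
\begin{align}\label{nbhd}
d(m)\le W,\quad |m'-m|\le W,\quad t_m\ge KW\qquad\Longrightarrow\qquad d(m')\le KW.
\end{align}
Indeed, take an ancestor $a$ of $m$ at time $t_m-KW$, with $K$ large enough. By \eqref{anc} and Lemma \ref{lem:g}(a), we have $a\preceq m'$. Hence $f(m')\ge f(a)-K\ge f(m)-KW$, and Lemma \ref{lem:g}(b) gives \eqref{nbhd}.

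We will use some auxiliary uniform random variables, independent of each other and of the noise. Let $\F_t$ be generated by all of them and by the noise before time $t$. The following two lemmas are proved in Appendix \ref{APP}. The first says that ties between distant positions are unlikely, even relative to a rare event.

\begin{lemma}\label{lem:tie}
Let $\tau\ge M^{16}$ and $0\le t\le T-\tau^{30}$, and let $\cR\subset\R$ be an $\F_t$-measurable set. Then
\begin{align}
\PP\big(\cR\cap\G_\tau(t)\ne\emptyset,\ \diam\G_\tau(t)>\tau^{30}\big)&\le\frac CM\,\PP\big(\cR\cap\G_{2\tau}(t)\ne\emptyset\big)+\negl,\label{tie1}\\
\PP\big(\G_{\tau^{5/6}}(t)\subset\cR,\ \diam\G_\tau(t)>\tau^{30}\big)&\le\frac CM\,\PP\big(\cR\cap\G_M(t)\ne\emptyset\big)+\negl.\label{tie2}
\end{align}
\end{lemma}

The second replaces the coalescence of geodesics.

\begin{lemma}\label{lem:coal}
Let $W\ge M$ and $2W^6\le T$. There is a deterministic $\ell\in[W^6,2W^6]$ such that, for each $(t,y)$, the following event $\mathcal C(t,y)$ has probability at least $1-K/M$:
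\[
|h(a,m)+h(b,m')-h(a,m')-h(b,m)|\le M
\]
for all $a,b\in\{t\}\times[y-W,y+W]$ and all $m,m'\in\{t+\ell\}\times[y-\ell^{4/5},y+\ell^{4/5}]$.
\end{lemma}

\subsection{An adapted interface with few contacts}\label{SS32}

Let $k_*=\lceil1/\eta\rceil$. For $0\le k\le k_*$, a \emph{block} of level $k$ is an interval $I=[t_I,t_I+M^k)$ with $t_I\in M^k\Z\cap[0,T)$. Its \emph{children} are the blocks of level $k-1$ inside it. The unique block of level $k_*$ is the \emph{root}.

Each block $I$ will receive an $\F_{t_I}$-measurable \emph{cut}. This is a partition of $\R$ into a left half-line $C_I^-$ and a right half-line $C_I^+$, with common endpoint $y_I$. For $t_m\ge t_I$ and $f(m)>-\infty$, put
\[
f_I^\pm(m)=\max_{x\in C_I^\pm}\big\{f(t_I,x)+h((t_I,x),m)\big\},\qquad
e_I^\pm=f-f_I^\pm,\qquad e_I=\max\{e_I^+,e_I^-\}.
\]
Thus $e_I^\pm(m)$ is the cost of reaching $m$ from a prescribed side of the cut, and $\min\{e_I^+,e_I^-\}=O(K)$. The functions $f_I^\pm$ have their own ancestors, which we call $\pm$-ancestors. For $t_I\le t_a\le t_m$, Lemma \ref{lem:lpp}(b) gives
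\begin{align}
&e_I^\pm(m)\le e_I^\pm(a)+K&&\text{if $a$ is an ancestor of $m$},\label{anc1}\\
&e_I^\pm(a)\le e_I^\pm(m)+K,\quad d(a)\le d(m)+e_I^\pm(m)+K&&\text{if $a$ is a $\pm$-ancestor of $m$}.\label{anc2}
\end{align}

Call $m$ a \emph{left point} for $I$ if $e_I^+(m)>M^2$, and a \emph{right point} if $e_I^-(m)>M^2$. By Lemma \ref{lem:lpp}(e), at each time every left point lies strictly to the left of every right point. Let $R_I(t)$ be the closed interval from the supremum of the left points to the infimum of the right points at time $t$.

We now define the cuts, starting from the root. Blocks that start before time $M$ are cut at $r/2$. The first child of a block inherits its cut. For any other child $I'$ of $I$, choose $y_{I'}$ uniformly in $R_I(t_{I'})$, using a new auxiliary variable. Put the point $y_{I'}$ itself in $C_{I'}^-$ exactly when it is a left point for $I$. By induction, $(t,-t)$ is always a left point and $(t,r+t)$ is always a right point, so these intervals are bounded. On the negligible event that an interval is not defined, cut at $r/2$.

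In every case, $C_{I'}^-$ contains no right point for $I$, and $C_{I'}^+$ contains no left point for $I$. Therefore
\begin{align}\label{parent}
e_I^\pm(m)\le e_{I'}^\pm(m)+2M^2\qquad\text{if $I'$ is a child of $I$ and $t_m\ge t_{I'}$}.
\end{align}

A point $m$ is a \emph{$\lambda$-junction} for $I$ if $d(m)\le\lambda$ and $e_I(m)\le\lambda$. Junctions persist. Indeed, if $m$ is a $\lambda$-junction and $d_{m,*}(m')\le K$, then
\begin{align}\label{persist}
d(m')\le\lambda+K,\qquad f(m')\le f(m)+h(m,m')+\lambda+K,\qquad e_I(m')\le2\lambda+K.
\end{align}
Put $\lambda_k=10^kM^{16}$. A block $I$ of level $k$ is \emph{active} if it has a $\lambda_k$-junction at some time in $[t_I,t_I+M^k+M]\cap[0,T]$. By \eqref{parent}, the parent of an active block is active. For the root, $e_I(*)=|D_r+s|$, so \eqref{persist} with $m'=*$ gives
\begin{align}\label{root}
\text{the root is active}\quad\Longrightarrow\quad|D_r+s|\le M^{17}.
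\end{align}

\begin{proposition}\label{prop:active}
There is an absolute constant $k_0\geq 17$ such that, for each block $I$ of level $k+1$ with $k\ge k_0$,
\[
\E\,\#\{\text{active children of }I\}\le K\,\PP(I\text{ is active})+\negl .
\]
\end{proposition}

\begin{proof}
Put $\tau_0=3\lambda_k\in[M^{16},M^{17}]$ and $\tau_j=\tau_{j-1}^{7/6}$ for $1\le j\le23$. Then $\tau_{23}\ge\tau_0^{32}$. Put $W_j=\tau_j^{30}$, and let $\ell$ be given by Lemma \ref{lem:coal} with $W=W_{23}$. These scales are bounded by an absolute power of $M$. Choose $k_0$ with $\ell\le M^{k_0}$.

\step{i} \emph{Reduction to events at the starting times.}
Let $\mathcal T$ be the set of starting times $t$ of children of $I$ such that $t_I<t\le T-M^k$. Write $y(t)$ for the endpoint of the cut of the child that starts at $t$. Let $B_t$ be the event that $I$ has a $\tau_0$-junction at time $t$ and that $\G_{\tau_0}(t)$ meets both sides of this cut.

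If a child is active, then $\G_{\tau_0}$ meets both sides of its cut, by \eqref{anc2}. By \eqref{parent} and \eqref{persist}, its junction also gives $I$ a $\tau_0$-junction at all later times. So $B_t$ holds at the start $t\in\mathcal T$ of every active child, apart from the first two active children and the last child. It remains to count the $t\in\mathcal T$ for which $B_t$ holds. Note that $B_t$ implies that $I$ is active.

\step{ii} \emph{Discarding three kinds of times.}
Let $\cR=\{x:e_I(t,x)\le3\tau_0\}$, and note that $3\tau_0\le\lambda_{k+1}$. First discard $t$ if $B_t$ holds and $\diam\G_{\tau_0}(t)>W_0$, or if for some $1\le j\le23$,
\[
\G_{\tau_{j-1}/2}(t)\subset\cR\quad\text{and}\quad\diam\G_{\tau_j}(t)>W_j .
\]
Since $\tau_j^{5/6}\le\tau_{j-1}/2$, Lemma \ref{lem:tie} bounds the probability of this by $CM^{-1}\PP(I\text{ is active})+\negl$.

Next discard $t$ if $B_t$ holds, $\diam\G_{\tau_0}(t)\le W_0$, and $R_I(t)$ has length at least $MW_0$. Given the noise and the cut of $I$, the uniform point $y(t)$ then has to fall in a prescribed interval of length $W_0$. So this has probability at most $M^{-1}\PP(I\text{ is active})$.

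Finally discard $t$ if $B_t$ holds and $\mathcal C(t,y(t))$ fails. The event $\mathcal C(t,y(t))$ is $\F_{t+M^k}$-measurable, and it fails with conditional probability at most $K/M$ given $\F_t$. Since $\#\mathcal T\le M$, it fails w.o.p.\ at most $K$ times.

The expected number of discarded times thus obeys the desired bound. Let $t_0<t_1<\cdots$ be the remaining times at which $B_t$ holds. We show that there are at most $24$ of them.

\step{iii} \emph{Each remaining time enlarges the set on which $e_I$ is small.}
We claim that for $0\le j\le23$ and all $t'\in[t_j+\ell,T]$,
\begin{align}\label{stage}
e_I\le3\tau_0\quad\text{on }\G_{\tau_j/2}(t'),
\end{align}
and that, if $j\ge1$, the oscillation of $e_I^+$ on this set is $O(M)$.

We argue by induction, writing $t=t_j$ and $y=y(t)$. As $t$ was not discarded, $\diam\G_{\tau_j}(t)\le W_j$; for $j\ge1$ this uses \eqref{stage} for $j-1$. This set meets both sides of the cut, so it lies in $[y-W,y+W]$. Let $a$ be a $\tau_0$-junction at time $t$, and choose $m^*$ at time $t+\ell$ with $d_{a,*}(m^*)\le K$. For $m$ at time $t+\ell$, put
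\[
F(m)=\max_{|x-y|\le W}\{f(t,x)+h((t,x),m)\},
\]
and define $F^\pm(m)$ in the same way from $f_I^\pm$. By \eqref{persist} and $e_I(a)\le\tau_0$,
\[
c^\pm\coloneqq F(m^*)-F^\pm(m^*)\le2\tau_0+K .
\]

Let $m\in\G_{2\tau_j/3}(t+\ell)$. Its ancestor at time $t$ lies in $\G_{\tau_j}(t)$, so $f(m)=F(m)+O(K)$. By \eqref{anc} and Lemma \ref{lem:g}(a), both $m$ and $m^*$ are within spatial distance $\ell^{4/5}$ of $y$. On $\mathcal C(t,y)$, the difference $h((t,x),m)-h((t,x),m^*)$ varies by at most $M$ over $|x-y|\le W$. Hence $F(m)-F^\pm(m)=c^\pm+O(M)$. Since $f_I^\pm(m)\ge F^\pm(m)-K$, we get
\[
e_I^\pm(m)\le c^\pm+O(M).
\]
If $j\ge1$, then \eqref{anc2} shows that the $\pm$-ancestors of $m$ also lie in $\G_{\tau_j}(t)$. In that case $f_I^\pm(m)=F^\pm(m)+O(K)$, and so $e_I^\pm(m)=c^\pm+O(M)$.

Now let $m'\in\G_{\tau_j/2}(t')$. Its ancestor at time $t+\ell$ lies in $\G_{2\tau_j/3}(t+\ell)$, so \eqref{anc1} gives $e_I^\pm(m')\le c^\pm+O(M)\le3\tau_0$. If $j\ge1$, its $\pm$-ancestors lie in that set too, and \eqref{anc2} gives $e_I^\pm(m')\ge c^\pm-O(M)$. This proves the claim.

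\step{iv} \emph{Conclusion.}
Suppose that $t=t_{24}$ exists. The interval $R_I(t)$ has length less than $MW_0$, and it contains $y(t)$, which is within $W_0$ of a point of $\G_{\tau_0}(t)$. Hence there are a left point and a right point within $2MW_0$ of that point. By \eqref{nbhd}, both lie in $\G_{KMW_0}(t)\subset\G_{\tau_{23}/2}(t)$. But $e_I^+>M^2$ at the left point and $e_I^+\le K$ at the right point. This contradicts Step (iii) with $j=23$.
\end{proof}

Our interface is given by the cuts of level zero. Write $y_n=y_{[n,n+1)}$. An integer $n\in[M,T)$ is a \emph{contact time} if $\G_{\sqrt M}(n)$ has a point within $\sqrt M$ of the interval between $y_{n-1}$ and $y_n$.

\begin{proposition}\label{prop:contact}
The expected number of contact times is at most
\[
M^{k_0+2}\,\PP(|D_r+s|\le M^{17})+\negl .
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:active} at the upper levels, and use the trivial factor $M$ at each of the $k_0$ lowest levels. Since $k_*$ is fixed, \eqref{root} shows that the expected total number of active blocks is at most $KM^{k_0}\PP(|D_r+s|\le M^{17})+\negl$.

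Let $n$ be a contact time, with witness $x$. Suppose that $y_{n-1}\le y_n$; the other case is symmetric. The point $m_+=(n-1,x+2\sqrt M)$ is to the right of $y_{n-1}$, and $m_-=(n,x-2\sqrt M)$ is to the left of $y_n$. By \eqref{nbhd}, $d(m_\pm)\le M$. By \eqref{parent}, $e_I^\pm(m_\pm)\le2k_*M^2$ for every block $I\supset[n-1,n+1)$.

Let $m=(n+M/2,x)$ if $n\le T-M$, and $m=*$ otherwise. Then $m_\pm\preceq m$, and Lemmas \ref{lem:lpp} and \ref{lem:g}(b) give $f_I^\pm(m)+g(m)\ge H-M^3$. In the first case, $m$ is a $\lambda_0$-junction, so the smallest such block $I$ is active. Each block is the smallest one for at most $M$ values of $n$. The second case concerns at most $M$ values of $n$. There we take $I$ to be the root and get $|D_r+s|\le M^{17}$.
\end{proof}

\subsection{Removing a strip along the interface}\label{SS33}

Put
\[
\Phi(r,s)=\tfrac12\,\E\log\big(1+e^{2(D_r+s)}\big).
\]

\begin{proposition}\label{prop:strip}
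We have $|\Phi(r,s)-\Phi(r-1,s)|\le M^{k_0+3}\,\PP(|D_r+s|\le M^{17})+\negl$.
\end{proposition}

\begin{proof}
\step{i} \emph{The new noise.}
A point $p$ with $n\le t_p<n+1$ gets the label $-$, $0$, or $+$ according to whether $x_p$ lies in $(-\infty,y_n)$, $[y_n,y_n+1)$, or $[y_n+1,\infty)$. Let $\iota p=(t_p,x_p-1)$ if the label is $+$, and $\iota p=p$ otherwise. Delete the points of $\Pi$ with label $0$, and move the others by $\iota$, keeping their weights. Call the result $\wt\Pi$, and define $\wt U$ and $\wt g$ from it.

Each $y_n$ is $\F_n$-measurable. Therefore, for every $n$, the new noise between times $n$ and $T$ has the law of the original noise and is independent of $\F_n$.

\step{ii} \emph{An exact interpolation.}
Put $Z(q)=U(o_-,q)+\mathrm{i}e^sU(o_+,q)$, so that $\log|Z|=f+O(1)$. Let $c_{o_-}=1$, $c_{o_+}=\mathrm{i}e^s$, and $c_q=w_qZ(q)$ for $q\in\Pi$. Below, $p$ ranges over $\Pi$ and the two sources. Then $c_q=w_q\sum_{p\prec q}c_p$. Let $\wt U_t$ be the chain sum that uses only the points of $\wt\Pi$ strictly after time $t$, and put
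\[
A_t=\sum_{t_p\le t}c_p\,\wt U_t(\iota p,*).
\]
Then $A_T=Z(*)$ and $A_0=\wt U(o_-,*)+\mathrm{i}e^s\wt U((0,r-1),*)$. Hence
\begin{align}\label{tele}
\Phi(r,s)-\Phi(r-1,s)=\E\log|A_T|-\E\log|A_0|.
\end{align}
The process $A_t$ changes only at the times $t=t_q$ with $q\in\Pi$. At such a time,
\[
A_t-A_{t-}=w_q\,\wt U(\iota q,*)\sum_{t_p<t_q}c_p\big(\ind_{\{p\prec q\}}-\ind_{\{\iota p\prec\iota q,\ q\text{ not deleted}\}}\big).
\]
Call $(p,q)$ a \emph{broken pair} if its term in this sum is nonzero. For a broken pair, $|x_q-x_p|\le t_q-t_p+1$, and the labels are neither both $-$ nor both $+$. There is no broken pair with $t_q<M$, since $r\ge10M$. By Lemma \ref{lem:g}(b),
\begin{align}\label{jump}
\log|A_n-A_{n-1}|\le K+\max\big\{f(p)+\wt g(n,x_q):(p,q)\text{ broken},\ n-1<t_q<n\big\}.
\end{align}
Put $H_n=\max_x\{f(n,x)+\wt g(n,x)\}$. For each pair in \eqref{jump}, there is $x$ with $|x-x_q|\le1$ and $p\preceq(n,x)$. So the maximum in \eqref{jump} is at most $H_n+K$. Lemmas \ref{lem:lpp} and \ref{lem:g}(b) also give $|H_n-H_{n-1}|\le K$.

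\step{iii} \emph{The interpolating sums do not cancel.}
We claim that w.o.p.
\begin{align}\label{nocancel}
\log|A_n|\ge H_n-K,\qquad n=0,1,\dots,T.
\end{align}
This is clear for $n=0$. Put $K_0=\lceil\log^3T\rceil$. For $n\le K_0$, the claim follows from $A_n=A_0$.

Let $n>K_0$. Condition on $\F_{n-1}$, on the positions of $\Pi$ at times in $(n-1,n)$, and on the positions of $\wt\Pi$ after time $n$. This fixes $\iota$ before time $n$. By Step (i), the weights of these two sets of points are still i.i.d., and $A_n$ is affine in each of them.

Consider $p\in\Pi$ with $n-1<t_p<n$, and $q\in\wt\Pi$ with $\iota p\prec q$ and $n<t_q<n+K_0$. Then
\[
\partial_{w_p}\partial_{w_q}A_n=Z(p)\,V\,\wt U(q,*),
\]
where $V$ is the sum over the possible sequences of points between $p$ and $q$. It is a nonzero polynomial with coefficients in $\{0,1\}$, and w.o.p.\ it involves at most $K$ weights. Differentiate further in the variables of a monomial of $V$ of maximal degree, and apply \eqref{anti}. We get, w.o.p.\ for all such pairs,
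\[
\log|A_n|\ge f(p)+\wt g(q)-K.
\]
If $n+K_0>T$, the same argument applies with $q=*$ and without $\partial_{w_q}$. Now let $m$ attain $H_{n-K_0}$. W.o.p.\ there is such a pair with $m\preceq p$. For this pair, $f(p)\ge f(m)-K$ and $\wt g(q)\ge\wt g(m)-K$, which proves \eqref{nocancel}.

\step{iv} \emph{Only contact times contribute.}
Let $E_n$ be the event that the maximum in \eqref{jump} is at least $H_n-K$, with $K$ large enough. By \eqref{jump} and \eqref{nocancel}, w.o.p.
\begin{align}\label{incr}
\big|\log|A_n|-\log|A_{n-1}|\big|\le K\ind_{E_n}+\negl .
\end{align}
The event $E_n$ is determined by $\F_n$ and by the new noise after time $n$. By Step (i), its probability does not change if we substitute the original noise after time $n$.

After this substitution, the event provides a broken pair $(p,q)$, and a point $m=(n,x)\succeq p$ with $|x-x_q|\le1$, such that $f(p)+g(m)\ge H-K$. In particular $n>M$ and $d(m)\le K$. Since $f(p)+g(p)\le H+K$, we also have $g(p)\le g(m)+K$. It follows that $d_{p,*}(m)\le K$ and $h(p,m)\le K$. By Lemmas \ref{lem:g}(a) and \ref{lem:shape}, these two bounds force $n-t_p\le K$.

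Thus $p$ and $q$ are within distance $K$ of $m$, and their labels are neither both $-$ nor both $+$. So for some integer $n'\in[n-K,n)$, the interval between $y_{n'-1}$ and $y_{n'}$ comes within $K$ of $x$. By \eqref{nbhd}, $d(n',x)\le K$. We have $n'\ge M$, because the earlier cuts are far from the light cones of both sources. Hence $n'$ is a contact time, and
\[
\sum_n\PP(E_n)\le K\,\E\,\#\{\text{contact times}\}+\negl .
\]
We conclude by \eqref{tele}, \eqref{incr}, and Proposition \ref{prop:contact}.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

We use \eqref{rev} throughout.

\step{i} \emph{Spatial increments.}
Let $\zeta$ be independent of the noise, with distribution function $(1+e^{-2x})^{-1}$, and put $X_r=D_r+\zeta$. Then $\E X_r=0$ and $\Phi(r,s)=\E(X_r+s)_+$. For an even integer $\kappa\ge2$, Taylor's formula gives
\[
\E X_r^\kappa-\E X_{r-1}^\kappa=\kappa(\kappa-1)\int_\R s^{\kappa-2}\big(\Phi(r,s)-\Phi(r-1,s)\big)\,ds .
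\]
By Lemma \ref{lem:shape}, $\|X_r\|_{\kappa'}=O(T)$ for every $\kappa'$, so the range $|s|>T^2$ contributes $o(1)$. Put $\Lambda=M^{k_0+3}$. For $10M\le r\le2T$, Proposition \ref{prop:strip} yields
\[
\E X_r^\kappa\le\E X_{r-1}^\kappa+C\Lambda^2\,\E(|D_r|+\Lambda)^{\kappa-2}.
\]
For $0\le r\le10M$, Lemma \ref{lem:g}(b) gives $\|X_r\|_\kappa\le\Lambda$. Also $\|D_r\|_\kappa\le\|X_r\|_\kappa$. Hence $S=\Lambda+\sup_{0\le r'\le r}\|X_{r'}\|_\kappa$ satisfies $S^\kappa\le C\Lambda^\kappa+Cr\Lambda^2S^{\kappa-2}$, and so
\[
\|D_r\|_\kappa\le CM^{k_0+3}(1+r)^{1/2}.
\]
This extends to $r>2T$, where the law of $D_r$ no longer depends on $r$. Rounding $T$ to an integer changes $g$ by $O(K)$. Since $k_0$ is an absolute constant and $\eta$ is arbitrarily small, part (ii) follows.

\step{ii} \emph{From fluctuations to locality.}
Put $\bar\sm(t)=\E\log|u(t,0)|$. Call $\chi$ \emph{admissible} if $\|\log|u(t,0)|-\bar\sm(t)\|_\kappa\le t^{\chi+o(1)}$ for every $\kappa$. By Lemma \ref{lem:shape}, $1/2$ is admissible and $\bar\sm(t)/t\to\mu$.

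Let $\chi\in[1/3,1/2]$ be admissible, and let $o=(0,0)$. By a union bound and Lemma \ref{lem:g}(b), w.o.p.\ $g(m)=\bar\sm(T-t_m)+O(KT^\chi)$ for all $m$. With $T=2t$, this gives
\[
g(o)=\max_{t_m=t}h(o,m)+\bar\sm(t)+O(KT^\chi).
\]
The maximum has expectation $\bar\sm(t)+O(K)$. Thus $|\bar\sm(2t)-2\bar\sm(t)|\le t^{\chi+o(1)}$, and iteration gives $|\bar\sm(t)-\mu t|\le t^{\chi+o(1)}$. So w.o.p., for all $m$,
\begin{align}\label{final}
g(m)=\mu(T-t_m)+O(KT^\chi).
\end{align}

For fixed $m\succeq o$, the variable $h(o,m)$ has the law of $h(p,(T,0))$ with $p=(T-|om|,0)$, and the latter is at most $g(p)+K$. Hence w.o.p.\ $h(o,m)\le\mu|om|+KT^\chi$ for all lattice points $m\succeq o$. Since $|om|\le t_m-x_m^2/(2t_m)$, Lemma \ref{lem:lpp}(b) and \eqref{final} give
\[
d_{o,*}(m)\ge c\,x_m^2/T-KT^\chi\qquad\text{for all }m.
\]
Take $J=\lceil T^{(1-\chi)/2-\eps}\rceil$ with $\eps$ small. Since $\chi\ge1/3$, we have $JK\le T^\chi$. By Lemma \ref{lem:lpp}(d), w.o.p.
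\begin{align}\label{local}
|U_J(o,*)/U(o,*)-1|\le\exp(-T^{\chi+\eps}).
\end{align}
Here $U_J(o,*)$ depends only on the noise with $|x|\le\rho\coloneqq3T^{(1+\chi)/2+\eps}$.

\step{iii} \emph{From locality to fluctuations.}
By \eqref{local}, $g(0,0)$ and $g(0,3\rho)$ are w.o.p.\ within $1$ of two independent, identically distributed variables. By part (ii), these differ w.o.p.\ by at most $K\sqrt\rho$. So each of them is w.o.p.\ within $K\sqrt\rho$ of its median. As $\eps$ is arbitrary, $(1+\chi)/4$ is admissible.

The iterates of $\chi\mapsto(1+\chi)/4$ decrease from $1/2$ to $1/3$, so $1/3$ is admissible. Now \eqref{final} and the Borel--Cantelli lemma along integer $T$ give part (i), and \eqref{local} gives part (iii).

\step{iv} \emph{The lower bound.}
We use a change of measure, as in \cite{NP,Cha}. Take $\chi=1/3$ and $J$ as above. Put $\delta=T^{1/6-\eps}$, and fix an integer $j\ge1$. By dilation, $h_J((j\delta,0),*)$ has the law of $h_J(o,*)$ for a noise of intensity $(1-j\delta/T)^2$. The relevant region has area $O(T^{5/3+\eps})$, and $(\delta/T)^2T^{5/3+\eps}\to0$. So the laws of $h_J((j\delta,0),*)$ and $h_J(o,*)$ are at total variation distance $o(1)$.

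The estimate \eqref{local} also holds with $(j\delta,0)$ in place of $o$. Moreover, $g(o)=g(j\delta,0)+j\mu\delta+o(\delta)$ by Lemma \ref{lem:g}(c). Therefore, uniformly in $v$,
\[
\PP(|g(o)-v|\le\mu\delta/4)\le\PP(|g(o)-v-j\mu\delta|<\mu\delta/2)+o(1).
\]
The events on the right are disjoint for different $j$. Hence the left side tends to zero uniformly in $v$, which proves part (iv). \qed

\begin{remark}
A matching lower bound would require a lower bound on $\Phi(r,s)-\Phi(r-1,s)$, at least after averaging in $r$ and $s$. Our argument controls only the modulus of this difference. Inserting a strip creates new paths, and we have not shown that their gain outweighs the cancellations they cause.
\end{remark}

\appendix

\section{Proofs of Lemmas \ref{lem:tie} and \ref{lem:coal}}\label{APP}

\begin{proof}[Proof of Lemma \ref{lem:tie}]
We break a tie by slightly compressing the noise around one of the competing positions. Compression preserves the chains there and leaves room for additional growth, while it hardly changes the law of the noise.

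\step{i} \emph{Localization.}
Put $\ell=\tau^{30}$, $J=\lceil\ell^{1/5}\rceil$, $\rho=\ell^{4/5}$, and
\[
Y(x)=f(t,x)+\max_{|x'-x|\le\rho}\big\{h_J((t,x),(t+\ell,x'))+g(t+\ell,x')\big\}.
\]
By Lemma \ref{lem:g}(a) and \eqref{loc}, w.o.p.
\begin{align}\label{Y}
Y(x)=f(t,x)+g(t,x)+O(K),\qquad \max Y-Y(x)=d(t,x)+O(K).
\end{align}
Condition on $\F_t$ and on the noise after time $t+\ell$, and let $\PP$ denote the conditional law until the last sentence of the proof. The set $\cR$ is now fixed, and $Y(x)$ depends only on the noise in $[t,t+\ell]\times[x-4\rho,x+4\rho]$. We use only polynomially many w.o.p.\ events. By Markov's inequality, they remain overwhelming, outside a negligible set of conditionings.

Let $n_1=\lceil\log^2T\rceil$, $W=30n_1\rho$, and $B_i=[iW,(i+1)W)$. Let $Y_i^{\rm far}$ be the maximum of $Y$ at distance at least $3W$ from $B_i$. For $i\in\Z$ and $v\in\tau\Z$, let $E_{i,v}$ be the event that
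\[
v\le\max Y<v+\tau,\qquad Y_i^{\rm far}\ge v-2\tau,
\]
and, in addition,
\begin{align*}
&\max_{\cR\cap B_i}Y\ge\max Y-\tfrac54\tau&&\text{in the case of \eqref{tie1}},\\
&\max_{\cR\cap B_i}Y=\max Y\ge\max_{\R\setminus\cR}Y+\tfrac12\tau^{5/6}&&\text{in the case of \eqref{tie2}}.
\end{align*}
We have $W=o(\ell)$. By \eqref{Y}, the event to be estimated is thus covered w.o.p.\ by $O(T^3)$ of the events $E_{i,v}$. Fix a large $D$. It suffices to treat those with $\PP(E_{i,v})\ge T^{-D}$.

\step{ii} \emph{Compression.}
Divide each of $[t,t+\ell]\times B_{i\pm1}$ into $n_1$ zones of width $30\rho$. The law $\PP(\cdot\mid E_{i,v})$ has relative entropy at most $D\log T$ with respect to $\PP$. Relative entropy with respect to a product measure is superadditive. By Pinsker's inequality, there is on each side a zone in which conditioning on $E_{i,v}$ changes the law of the noise by $o(1)$ in total variation. Let $x_-$ and $x_+$ be the spatial centers of these zones, and put $Q=[t,t+\ell]\times[x_-,x_+]$.

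For $1\le j\le M$, put $\delta=10j\tau/\mu\le C\tau^{17/16}$. Let $\phi$ be the dilation with center $(t,x_-)$ and ratio $1-\delta/\ell$. It changes the spatial coordinate by less than $1$ on $Q$. Define a new noise by applying $\phi$ to the points in $Q$, filling $Q\setminus\phi Q$ with independent noise, and keeping everything outside $Q$. Primes refer to this noise.

The new noise is Poisson, with intensity $(1-\delta/\ell)^{-2}$ on $\phi Q$ and $1$ elsewhere. We have $(\delta/\ell)^2|Q|\le\tau^{-3}$. By concentration of the number of points in $\phi Q$, its log-likelihood ratio is $o(1)$ w.o.p. Hence its law $\PP'$ satisfies
\begin{align}\label{contig}
\PP'(A)\le(1+o(1))\PP(A)+\negl\qquad\text{for all events }A.
\end{align}
In particular, all our w.o.p.\ estimates hold for the new noise.

\step{iii} \emph{The effect on $Y$.}
Outside $[x_--5\rho,x_++5\rho]$, we have $Y'=Y$.

Let $x\in[x_-+5\rho,x_+-5\rho]$, an interval that contains $B_i$. Put $a=(t,x)$, and let $b$ range over $\{t+\ell\}\times[x-\rho,x+\rho]$. By Lemma \ref{lem:g} and \eqref{loc}, w.o.p.
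\[
g'(a)=g'(\phi a)+O(K)=\max_b\{h_J'(\phi a,\phi b)+g'(\phi b)\}+O(K).
\]
Here $h_J'(\phi a,\phi b)=h_J(a,b)$ exactly. Also $g'(\phi b)=g(b)+\mu\delta+O(K\delta^{3/4})$, by Lemma \ref{lem:g}(b,c) and $g'(b)=g(b)$. Since $\frac{17}{16}\cdot\frac34<\frac45$, we obtain, w.o.p.\ for all these $x$,
\[
Y'(x)=Y(x)+10j\tau+O(\tau^{4/5}).
\]

It remains to consider the two intervals $|x-x_\pm|\le5\rho$. On $E_{i,v}$, we have $Y<v+\tau$ on each of them. By the choice of the zones, this inequality has probability $1-o(1)$ also without conditioning on $E_{i,v}$. By \eqref{contig}, the same is true of the event that $Y'<v+\tau$ on the interval. This last event depends only on the original noise in the zone and on the added noise. So it also has probability $1-o(1)$ given $E_{i,v}$.

\step{iv} \emph{Counting.}
Let $A$ be the event $\{\max_\cR Y\ge\max Y-\frac32\tau\}$ in the case of \eqref{tie1}, and $\{\max_\cR Y=\max Y\}$ in the case of \eqref{tie2}. Put
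\[
E_{i,v,j}=A\cap\big\{|Y_i^{\rm far}-v|\le2\tau,\ |\max Y-v-10j\tau|\le2\tau\big\}.
\]
By Step (iii), given $E_{i,v}$, the new noise belongs to $E_{i,v,j}$ with probability $1-o(1)$. By \eqref{contig}, $\PP(E_{i,v})\le2\PP(E_{i,v,j})$ for each $1\le j\le M$.

A configuration belongs to only $O(1)$ of the events $E_{i,v,j}$. Indeed, a maximizer of $Y$ determines $i$ up to $O(1)$ choices, then $Y_i^{\rm far}$ determines $v$ up to $O(1)$ choices, and then $\max Y$ determines $j$. Summing, we get
\[
\sum_{i,v}\PP(E_{i,v})\le\frac CM\,\PP(A)+O(T^{3-D}).
\]
Remove the conditioning and apply \eqref{Y} to the event $A$ to obtain both bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:coal}]
Put $a_\pm=(t,y\pm W)$, $m_\pm=(t+\ell,y\pm\ell^{4/5})$, and
\[
\Delta=h(a_-,m_-)+h(a_+,m_+)-h(a_-,m_+)-h(a_+,m_-).
\]
Then $\E\Delta=2\sm(|a_+m_+|)-2\sm(|a_-m_+|)$. For $\ell\ge W^6$,
\[
0\le|a_+m_+|-|a_-m_+|\le CW\ell^{-1/5}\le1.
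\]
Since $\sm(a)/a\to\mu$, some integer $n\in[W^6,\frac32W^6]$ satisfies $\sm(n+1)-\sm(n)\le2\mu$. Choose $\ell\in[W^6,2W^6]$ with $|a_-m_+|=n$. Then $\E\Delta\le K$ by \eqref{msup}. By Lemma \ref{lem:lpp}(e), $\Delta\ge-K$ w.o.p. Markov's inequality gives $\PP(\Delta>M/2)\le K/M$.

The expression in the lemma is the increment of $h$ over a rectangle of pairs of positions, and $\Delta$ is the increment over the largest such rectangle. These increments are additive, and each is at least $-K$ by Lemma \ref{lem:lpp}(e). The complement of a subrectangle consists of at most eight rectangles. Hence every increment lies in $[-K,\Delta+K]$, and the lemma follows.
\end{proof}

\end{document}
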